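\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathcal K}

\title{Contact metrics, torsion and negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a closed contact manifold admits an adapted contact metric of negative Ricci curvature if and only if its dimension is at least five. This is the contact counterpart of Lohkamp's theorem, and it holds for every contact structure. We also show that, in these dimensions, every closed contact manifold is almost K-contact, with negative Ricci curvature along the contact hyperplanes.
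\end{abstract}

\section{Introduction}

A basic problem of Riemannian geometry is to decide which signs of curvature restrict the underlying manifold. For negative Ricci curvature, the answer was unexpected. After Aubin \cite{aubin} had treated scalar curvature, Gao--Yau \cite{gy} found metrics with $\Ric<0$ on all closed 3-manifolds, and Lohkamp \cite{loh} did the same in every dimension at least three. This flexibility can disappear when the metric has to respect an additional structure. For instance, no closed $G_2$-structure on a closed manifold has negative Ricci curvature \cite{payne}.

On a contact manifold $(M^{2n+1},\xi)$, the natural metrics are the {\em contact metrics} $g=\alpha^2+\frac12d\alpha(\cdot,J\cdot)$, where $\xi=\ker\alpha$ and $J$ is a compatible complex structure on $\xi$. If $X$ is the Reeb field and $\tau=\mathcal L_Xg$ is the {\em torsion}, then
\begin{equation}\label{reeb}
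\Ric(X,X)=2n-\tfrac14|\tau|^2 .
\end{equation}
Chern and Hamilton \cite{ch} proposed the study of the energy $\int|\tau|^2$. Its critical points in dimension 3 were classified by Hozoori \cite{hoz} and by Mitsumatsu, Peralta-Salas and Slobodeanu \cite{mps}. Hozoori also showed that, for Anosov Reeb flows, entropy gives a global obstruction to prescribing $\Ric(X,X)$. Here we consider the realization problem for the sign of the whole Ricci tensor.

\begin{question}\label{q}
Which closed contact manifolds $(M,\xi)$ admit a contact metric of negative Ricci curvature?
\end{question}

For sectional curvature, the situation is rigid. No contact metric on a closed manifold is negatively curved, by work of Zeghib and Rukimbira, and Blair conjectured that nonpositively curved ones are flat. See \cite{blair,ruk,kro,per}. Moreover, nonpositive curvature forces tightness in dimension 3 \cite{ekm}. On the flexible side, Kim \cite{kim} obtained compatible metrics of negative scalar curvature on closed symplectic 4-manifolds. Contact metrics with $\Ric<0$ occur among the locally homogeneous $(\kappa,\mu)$-spaces (see \cite[Section 7.1]{li}), but we know of no general existence theorem. Lohkamp's conformal deformations are not available, since they destroy compatibility with $\xi$.

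\medskip
\noindent\fbox{\parbox{0.97\textwidth}{\textbf{Assumptions:} $(M,\xi)$ is a closed, cooriented contact manifold of dimension $2n+1\geq3$, and all objects are smooth. The contact structure is fixed, while the contact form may vary. In Sections~\ref{s4}--\ref{s6}, we assume $n\geq2$.}}
\medskip

Our main result answers Question~\ref{q} completely.

\begin{theorem}[Theorems~\ref{main} and \ref{three}]\label{intro}
Let $(M,\xi)$ be a closed contact manifold.

(i) If $\dim M\geq5$, then for every $K>0$ there is a contact metric $g$ adapted to $\xi$ with $\Ric\leq-Kg$.

(ii) If $\dim M=3$, then no contact metric on $M$ has negative Ricci curvature.
\end{theorem}

Part (i) applies equally to the standard spheres and to overtwisted structures. So in these dimensions, negative Ricci curvature carries no information about contact topology. Every almost contact structure on a closed manifold is homotopic to a contact structure \cite{bem}, so we also get the following.

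\begin{corollary}
A closed manifold admits a contact metric of negative Ricci curvature if and only if it is almost contact and has dimension at least five.
\end{corollary}

The main step of the proof concerns the opposite regime, in which the torsion is small. Metrics with $\tau=0$ are called {\em K-contact}, and they exist only on special contact manifolds. Rescaling $\alpha$ makes the torsion small, but flattens the transverse geometry at the same rate. We show that the torsion can be made small without this loss.

\begin{theorem}[Corollary~\ref{almost}]
If $\dim M\geq5$, then for all $K,\epsilon>0$ there is a contact metric adapted to $\xi$ with $|\tau|<\epsilon$ and $\Ric|_\xi\leq-Kg|_\xi$.
\end{theorem}

We start from the approximately holomorphic functions of Ibort, Mart\'inez-Torres and Presas \cite{imp}, which extend Donaldson's construction \cite{don} and underlie the open books of Giroux and Mohsen \cite{gir}. At a small scale, the binding is modeled on a complex hypersurface $D\subset\C^n$. The complement of $D$ has a K\"ahler--Einstein metric with a cusp along $D$. Closing this cusp would normally create positive curvature. We add a large multiple of the angular form of the open book to $\alpha$, as in \cite{tw}, and find that the cusp can then be replaced by the product of $D$ with a large negatively curved disk. Two oscillations of the complex structure finish the proof. The first makes the Ricci curvature uniformly negative along the disk, and the second makes it negative along the Reeb field.

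Section~\ref{s2} contains the background on contact metrics, and Section~\ref{s3} the two analytic theorems we rely on. In Section~\ref{s4}, we build the local models. They are glued in Section~\ref{s5}, and Section~\ref{s6} treats the Reeb direction. Section~\ref{s7}, which is independent of the construction, is devoted to dimension 3.

\section{Contact metrics and Ricci curvature}\label{s2}

We refer to \cite{blair} for the general theory, including \eqref{reeb}. Norms of tensors are the full tensor norms.

\subsection{Compatible metrics and cylinders}

We write a contact metric as $g=\alpha^2+g_\xi$, where $g_\xi=\frac12d\alpha(\cdot,J\cdot)$ on $\xi$ and $g_\xi(X,\cdot)=0$. The derivative $\nabla_X$ preserves $X$, $\xi$ and $J$.

Suppose $G$ is a symmetric 2-tensor that is positive definite on $\ker\alpha$. Write $\frac12d\alpha=G(B\cdot,\cdot)$ on $\ker\alpha$ and put $J=B(-B^2)^{-1/2}$. This defines a contact metric $g[\alpha,G]$, depending smoothly on $\alpha$, $d\alpha$ and $G$. It agrees with $G$ on $\ker\alpha$ wherever $G$ is already compatible with $\frac12d\alpha$.

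An {\em exact almost K\"ahler structure} on a manifold $N$ is a pair $(\lambda,g)$, where $\frac12d\lambda$ is symplectic and $g$ is compatible with it. Its {\em cylinder} is $N\times\R$, with the contact form $dt+\lambda$ and the contact metric $(dt+\lambda)^2+g$. A cylinder is K-contact and has $\Ric|_\xi=\Ric_g-2g$. From now on, $U$ is the closed unit ball in $\R^{2n}$.

\begin{definition}
A {\em negative family} is a $C^\infty$-compact set $\K$ of exact almost K\"ahler structures on $U$ with negative Ricci curvature. A contact metric is {\em $(\K,j)$-cylindrical} if every point is the image of $(0,0)$ under an embedding of $U\times[-j,j]$ which pulls $(\alpha,g)$ back to within $1/j$, in $C^j$, of the cylinder of a member of $\K$.
\end{definition}

\subsection{Varying the complex structure}

On an almost K\"ahler manifold, let $\mathcal S$ be the bundle of symmetric endomorphisms anticommuting with $J$. Through the metric, these are the real parts of complex symmetric bilinear forms. They are trace free, and for $E\in\mathcal S$ the metric $g(e^{2E}\cdot,\cdot)$ is compatible with the same symplectic form. We use the same notation on a contact hyperplane field.

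\begin{lemma}\label{curv}
Let $(Z,g_Z)$ and $(N,g)$ be Riemannian manifolds, and let $E$ be a field of trace free symmetric endomorphisms of $TN$ depending on a point of $Z$. For $V\in TZ$ and $Y\in TN$, the metric $g_Z+g(e^{2\epsilon E}\cdot,\cdot)$ satisfies
\begin{align*}
\Ric(V,V)&=\Ric_Z(V,V)-\epsilon^2|\partial_VE|^2+O(\epsilon^3)|V|^2,\\
\Ric(V,Y)&=\epsilon\,(\dv_g\partial_VE)(Y)+O(\epsilon^2)|V||Y|,\\
\Ric(Y,Y)&=\Ric_g(Y,Y)+O(\epsilon)|Y|^2 .
\end{align*}
The errors are controlled by $C^2$ bounds on the data.
\end{lemma}

\begin{proof}
The slices $Z\times\{x\}$ are totally geodesic. The fibers $\{z\}\times N$ have shape operators $S_V=\epsilon\partial_VE+O(\epsilon^2)$, and $\tr S_V=0$ because their volume form does not depend on $z$. The traced Riccati and Codazzi equations therefore read $\Ric(V,V)=\Ric_Z(V,V)-\tr S_V^2$ and $\Ric(V,Y)=(\dv S_V)(Y)$. The last formula follows from smoothness in $\epsilon$.
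\end{proof}

\section{Elements from approximately holomorphic and K\"ahler--Einstein geometry}\label{s3}

\subsection{Approximately holomorphic functions and their limits}

Fix a contact form $\alpha$ and a contact metric $g$ on $(M,\xi)$. We use the main theorem of \cite{imp}, in the form stated in the proof of \cite[Th\'eor\`eme 10]{gir}.

\begin{theorem}[Ibort--Mart\'inez-Torres--Presas]\label{imp}
There are $C,\eta>0$ and, for all large $k$, functions $s_k:M\to\C$ with
$$|s_k|\leq C,\qquad|ds_k-iks_k\alpha|\leq Ck^{1/2},\qquad|\bar\partial_\xi s_k|\leq C,$$
such that $|\partial_\xi s_k|\geq\eta k^{1/2}$ wherever $|s_k|\leq\eta$.
\end{theorem}

We also fix complex symmetric bilinear forms $\tilde Q_1,\dots,\tilde Q_l$ on $\xi$ which span all such forms at every point.

Let $d^c=i(\bar\partial-\partial)$. On $\C^n$, put $\lambda_0=\frac12d^c|z|^2$, so that $\omega_0=\frac12d\lambda_0$ is the standard K\"ahler form. The cylinder of $\C^n$ is the Heisenberg group $(\HH,\alpha_0,g_0)$, with $\alpha_0=dt+\lambda_0$. Its automorphisms act transitively and cover the affine unitary maps of $\C^n$.

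By Darboux's theorem, every $p\in M$ is the center of a chart in which $\alpha=\alpha_0$, and $g=g_0$ at the origin. We choose these charts with uniform size and uniform $C^\infty$ bounds. Composing with $(z,t)\mapsto(z/\sqrt k,t/k)$ gives charts $\Phi_{k,p}$ whose domains exhaust $\HH$. For $g_k=k^2\alpha^2+kg_\xi$, we have
$$\Phi_{k,p}^*(k\alpha)=\alpha_0,\qquad \Phi_{k,p}^*g_k\to g_0\ \text{ in }C^\infty_{loc},\text{ uniformly in }p.$$

\begin{definition}
A {\em model} is a tuple $\m=(s,Q_1,\dots,Q_l)$. Here $s=e^{it-|z|^2/2}f(z)$ is a function on $\HH$ with $f$ entire, the $Q_i$ are constant complex symmetric bilinear forms on $\C^n$, and
$$|s|\leq C_0,\qquad|s|+|\partial_\xi s|\geq C_0^{-1},\qquad C_0^{-1}|v|^4\leq\sum_i|Q_i(v,v)|^2\leq C_0|v|^4 .$$
The constant $C_0$ is fixed, and large in terms of $C$, $\eta$ and the $\tilde Q_i$.
\end{definition}

By Montel's theorem, the space of models is compact, and its $C^0_{loc}$ and $C^\infty_{loc}$ topologies agree. The form of $s$ is equivalent to the equations $\partial_ts=is$ and $\bar\partial_\xi s=0$, so the automorphisms of $\HH$ act on models. We call a family $\Theta(\m)$ of smooth tensor fields on $\HH$ {\em natural} if it is equivariant and depends continuously on $\m$ in $C^\infty_{loc}$. The next lemma reduces our construction to the models.

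\begin{lemma}\label{transplant}
There are models $\m_{k,p}$ with the following property. To every natural $\Theta$ one can associate, linearly, tensor fields $\Theta_k$ on $M$ such that
$$\Phi_{k,p}^*\Theta_k-\Theta(\m_{k,p})\to0\ \text{ in }C^\infty_{loc}\text{ as }k\to\infty .$$
The convergence is uniform in $p$ and over compact families of natural tensors. Moreover, $(\alpha_0)_k=k\alpha$.
\end{lemma}

\begin{proof}
Take any points $p_k$, and pull $(s_k,k\tilde Q_i)$ back by $\Phi_{k,p_k}$. The forms subconverge to constant ones. By Theorem~\ref{imp}, the functions are locally uniformly Lipschitz, and $\partial_ts_k-is_k$ and $\bar\partial_\xi s_k$ tend to zero. So they subconverge to some $e^{it-|z|^2/2}f$ with $f$ entire.

On $\{t=0\}$, the functions $f_k=e^{|z|^2/2}s_k$ satisfy $f_k\to f$ and $\bar\partial f_k\to0$ locally uniformly. Since $\|\partial v\|_{L^2}=\|\bar\partial v\|_{L^2}$ for compactly supported $v$, we get $\partial f_k\to\partial f$ in $L^2_{loc}$. Hence the transversality estimate passes to the limit, which is a model. It follows that we can choose models $\m_{k,p}$ whose $C^0_{loc}$ distance from the pulled back data tends to zero uniformly in $p$.

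Choose a maximal $1$-separated set $\{p_i\}$ for $g_k$. Take a partition of unity $\{\chi_i\}$ supported in the balls of radius $2$, with derivatives bounded independently of $k$, and put
$$\Theta_k=\sum_i\chi_i\,(\Phi_{k,p_i})_*\Theta(\m_{k,p_i}).$$
Consider a sequence with $\m_{k,p_k}\to\m$. Boundedly many $p_i$ lie within a given distance of $p_k$. For each of them, the transition map between the two charts subconverges smoothly to an automorphism of $\HH$, which takes the limit of $\m_{k,p_i}$ to $\m$. By naturality, each tensor $(\Phi_{k,p_i})_*\Theta(\m_{k,p_i})$ converges to $\Theta(\m)$ in the chart at $p_k$. So does $\Theta_k$. The argument is unchanged if $\Theta$ varies in a compact family.
\end{proof}

\subsection{The Monge--Amp\`ere equation}

A complete K\"ahler manifold has {\em quasi-bounded geometry} if every point is the center of a local biholomorphism from a fixed ball, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives of every order. These maps, the {\em quasi-coordinates}, need not be injective. Let $C_b^\infty$ be the space of functions which are bounded in them, together with their derivatives of every order.

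\begin{theorem}[Cheng--Yau \cite{cy}, see also \cite{kob,ty}]\label{cy}
Let $(Y,\omega)$ have quasi-bounded geometry and complex dimension $n$, and let $F\in C_b^\infty$. There is a unique $u\in C_b^\infty$ such that $\omega+\frac14dd^cu$ is uniformly equivalent to $\omega$ and
$$(\omega+\tfrac14dd^cu)^n=e^{u+F}\omega^n .$$
The bounds on $u$ and the equivalence constant depend only on the bounds on $\omega$ and $F$.
\end{theorem}

\section{The local models}\label{s4}

In this section and the next, {\em uniform} means independent of the model and of the large parameter $L$ introduced below.

For a model $\m$, let $D=\{f=0\}\subset\C^n$. This is a smooth hypersurface with uniformly bounded geometry and a tubular neighborhood of uniform size. Let $\pi$ be the nearest point projection onto $D$. Fix $\Lambda$ so that $y:=\Lambda-\log|s|^2\geq4$ for all models, and put $\varphi=\arg s=t+\arg f$. The function $y$ is defined on $Y=\C^n\setminus D$, and
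\begin{equation}\label{basic}
dd^cy=4\omega_0,\qquad d\varphi-\alpha_0=-\tfrac12d^cy .
\end{equation}

\subsection{The complement of the hypersurface}

The following construction is classical for divisors in compact manifolds \cite{cg,kob,ty}, where the asymptotics were studied in \cite{sch}. We need it uniformly over all models.

\begin{proposition}\label{ke}
There are functions $u$ on $Y$ and $u_D$ on $D$, depending equivariantly and continuously on $\m$, with the following properties.

(1) The forms $\omega_Y=\omega_0+\frac14dd^c(u-2\log y)$ and $\omega_D=\omega_0|_D+\frac14dd^cu_D$ define K\"ahler metrics $g_Y$ and $g_D$ with $\Ric=-2$.

(2) The metric $g_Y$ has uniformly quasi-bounded geometry, and $g_D$ is uniformly equivalent to the induced metric. The functions $u$ and $u_D$ are uniformly bounded in $C_b^\infty$.

(3) As $y\to\infty$, uniformly and with all derivatives in quasi-coordinates,
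$$d^cu=\pi^*d^cu_D+o(1),\qquad g_Y=\pi^*g_D+\frac{dy^2+(d^cy)^2}{2y^2}+o(1).$$
\end{proposition}

\begin{proof}
By \eqref{basic}, the Carlson--Griffiths form
$$\omega_1=\omega_0-\tfrac12dd^c\log y=\Big(1-\frac2y\Big)\omega_0+\frac{dy\wedge d^cy}{2y^2}$$
is K\"ahler and complete. The function $P=\frac12|s|^2|dy|^2$ is a constant multiple of $|\partial_\xi s|^2$, so it is smooth on $\C^n$. Define $F$ by
$$e^{-F}=y^2|s|^2\frac{\omega_1^n}{\omega_0^n}=\Big(1-\frac2y\Big)^{n-1}\Big(\Big(1-\frac2y\Big)y^2|s|^2+P\Big).$$
By transversality, $F$ is uniformly bounded.

Where $y$ is bounded, we use Euclidean coordinates. At a point $p$ where $y_0=y(p)$ is large, translate so that $\pi(p)=0$. Use the coordinates $(w,f)$, where $w$ is the projection to $T_0D$, and substitute
\begin{equation}\label{quasi}
f=f(p)e^{-y_0\zeta},\qquad|\zeta|\leq\tfrac14 .
\end{equation}
Then $f$ is exponentially small, and $y=y_0(1+2\re\zeta)+O(1)$. Therefore, with all derivatives,
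$$\omega_1=\omega_0|_D+\omega_H+O(1/y_0),\qquad F=-\log P|_D+O(1/y_0).$$
Here $\omega_H$ is the area form of the hyperbolic metric $2|d\zeta|^2/(1+2\re\zeta)^2$ on $H=\{\re\zeta>-\frac12\}$.

So Theorem~\ref{cy} applies, with uniform bounds, to $(Y,\omega_1,F)$ and to $(D,\omega_0|_D,-\log P)$. Let $u$ and $u_D$ be the solutions. This proves (2). Uniqueness and the uniform bounds give equivariance and continuity in $\m$. Since $\omega_Y^n=e^{u-2\log y+y-\Lambda}\omega_0^n$, the Ricci form of $\omega_Y$ is $-\frac12dd^c(u-2\log y+y)=-2\omega_Y$.

For (3), take any sequence of models and points, normalized as above, with $y_0\to\infty$. Pass to a subsequence along which the models converge. The coordinates $(\pi,\zeta)$ are eventually defined on any compact subset of the limiting $D\times H$, and are asymptotically holomorphic. The functions $u$ subconverge to a solution in $C_b^\infty$ of the equation for $(D\times H,\omega_0|_D+\omega_H,-\log P)$. The function $u_D$ solves the same equation, so it is the limit. This proves (3). Finally, the limit metric is the product of $g_D$ with $H$, so $g_D$ also has $\Ric=-2$.
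\end{proof}

\subsection{The product of the hypersurface with a plane}

For large $L$, define
$$A(r)=r^2+r^4+2L^{7/2}e^{-\sqrt2L}\big(\cosh\sqrt2r-1-r^2\big),\qquad\rho=\tfrac12A' .$$
Let $\Sigma$ be the plane with the metric $g_\Sigma=dr^2+\rho^2d\varphi^2$ in polar coordinates. Its area form is $\omega_\Sigma=\frac12d(A\,d\varphi)$. Its curvature $K_\Sigma=-\rho''/\rho$ is negative and uniformly bounded with all derivatives, so $\Sigma$ has uniformly bounded geometry. On $\{r\leq2\}\cup\{r\geq L\}$, the curvature is at most a uniform negative constant. In between, it comes arbitrarily close to zero, which we now correct.

\begin{proposition}\label{disk}
There is a metric $g_*$ on $D\times\Sigma$, compatible with $\omega_D+\omega_\Sigma$, which has uniformly bounded geometry and satisfies $\Ric\leq-\kappa g_*$ for a uniform $\kappa>0$. It equals $g_D+g_\Sigma$ outside $\{1\leq r\leq L+2\}$, and depends equivariantly and continuously on $\m$.
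\end{proposition}

\begin{proof}
Let $E_i^\theta$ be the section of $\mathcal S$ over $(D,g_D)$ given by $\re(e^{\sqrt{-1}\theta}Q_i|_D)$. The tensor $Q_i|_D$ is holomorphic and $g_D$ is K\"ahler, so $\dv E_i^\theta=0$. The function $e_i=|E_i^\theta|^2$ does not depend on $\theta$, and $\partial_\theta E_i^\theta=E_i^{\theta+\pi/2}$ is orthogonal to $E_i^\theta$. Since $\dim D>0$, the sum $\sum e_i$ has a uniform positive lower bound.

Choose nonzero $1$-periodic functions $\chi_1,\dots,\chi_l$ with $|\chi_i|,|\chi_i'|\leq1$, whose supports are disjoint and avoid $\mathbb Z$. Put $\gamma_i=(\chi_i\chi_i')^2$, let $\bar\gamma_i>0$ be its mean, and choose periodic $B_i$ with $B_i''=\bar\gamma_i-\gamma_i$. Let $\psi(r)$ be a cutoff with uniformly bounded derivatives, equal to $1$ on $[2,L+1]$ and supported in $[1,L+2]$.

For a large $\nu$, let $m(r)$ be the integer $\lceil\rho((j+1)/\nu)\rceil$ on each interval $[j/\nu,(j+1)/\nu)$. For $r\geq1$, the ratio $m/\rho$ is at least $1$ and uniformly bounded. Define
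$$E=\psi\sum_i\chi_i(\nu r)E_i^{m\varphi},\qquad b=\psi\,\nu^{-2}\sum_iB_i(\nu r)e_i,$$
$$g_*=g_D(e^{2\epsilon E}\cdot,\cdot)+e^{-2\epsilon^2b}dr^2+e^{2\epsilon^2b}\rho^2d\varphi^2 .$$
The field $E$ is smooth, since it vanishes near the jumps of $m$. For fixed $\nu$, all covariant derivatives of $E$ and $b$ are uniformly bounded. The metric $g_*$ is compatible with $\omega_D+\omega_\Sigma$.

Where $\psi\neq1$, the product metric has uniformly negative Ricci curvature, and so does $g_*$ for small $\epsilon$. Now suppose $\psi=1$. At each point, at most one term of $E$ contributes. By the orthogonality above, the quadratic form $V\mapsto|\partial_VE|^2$ on $T\Sigma$ is
$$\sum_ie_i\big(\nu^2\chi_i'^2\,dr^2+\chi_i^2m^2d\varphi^2\big)\ \geq\ \sum_ie_i\gamma_i(\nu r)\,g_\Sigma .$$

To order $\epsilon^2$, the effect of $b$ is given by the linearized Ricci operator of the product metric. The function $b$ and its derivatives of order at most two are $O(1/\nu)$, except for $b_{rr}=\sum e_i(\bar\gamma_i-\gamma_i)$. This last term changes the Gauss curvature of $\Sigma$ by $-\epsilon^2b_{rr}$. Together with Lemma~\ref{curv}, this gives
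$$\Ric|_{T\Sigma}\leq\Big(K_\Sigma-\epsilon^2\sum_i\bar\gamma_ie_i+\frac{C\epsilon^2}{\nu}+C_\nu\epsilon^3\Big)g_\Sigma$$
with uniform constants. The mixed components are $O_\nu(\epsilon^2)$, because $\dv\partial_VE=0$. On $TD$ we have $\Ric=-2g_D+O_\nu(\epsilon)$.

Recall that $K_\Sigma<0$. We fix $\nu$ large, and then $\epsilon$ small. The two diagonal blocks are then at most $-c\epsilon^2$ and $-1$, for some $c>0$, while the square of the mixed block is $O(\epsilon^4)$. The claim follows.
\end{proof}

\section{Almost K-contact metrics on arbitrary contact manifolds}\label{s5}

\begin{theorem}\label{cyl}
If $\dim M\geq5$, there is a negative family $\K$ such that, for every $j$, the contact structure $\xi$ admits a $(\K,j)$-cylindrical contact metric.
\end{theorem}

\begin{proof}
{\em Step 1: a natural structure on each model.} Put $T=L^4$ and $a=(A-T)/(A+1)$. On $[L-1,L+6]$, with all derivatives as $L\to\infty$,
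\begin{equation}\label{asym}
a=L^{-1/2}e^{\sqrt2(r-L)}(1+o(1)),\qquad A-T=\sqrt2\rho\,(1+o(1)).
\end{equation}
For $r\in[L,L+6]$, define $|s|$ as a function of $r$ by $2/y=a(r)$. Extend it to a function on $[0,L+6]$ with positive derivative, which is a constant multiple of $r$ on $[0,L-1]$. By \eqref{asym}, we can do this so that $|s|$ and each of its derivatives are $O(e^{-c\sqrt L})$, for some $c>0$.

The coordinates $(\pi,r,\varphi,t)$ now identify a thin neighborhood of $D\times\R$ in $\HH$ with the region $\{r\leq L+6\}$ of $D\times\Sigma\times\R$. Outside it, put $a=2/y$ and $A=(T+a)/(1-a)$. Then $A$ is an increasing function of $|s|$ on all of $\HH$, and $A\,d\varphi$ is smooth.

Let $\chi$ be a fixed cutoff function of $r-L$. It equals $0$ for $r\leq L+3$, and equals $1$ for $r\geq L+4$ and outside the neighborhood. Define
$$\beta=\tfrac12\chi\,d^cu+\tfrac12(1-\chi)\pi^*d^cu_D,$$
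$$\alpha_L=(1-\chi a)(\alpha_0+A\,d\varphi)+\beta,\qquad G_L=\chi g_Y+(1-\chi)g_* .$$
For each $L$, these are natural tensors. In the next two steps, we construct a cylindrical chart at the origin of every model. By equivariance, this gives one at every point.

\medskip
{\em Step 2: the origin lies in $\{r\leq L+5\}$.} Consider the form
$$\alpha_*=dt+\lambda_0|_D+\tfrac12d^cu_D+A\,d\varphi,$$
which defines the cylinder of $(D\times\Sigma,g_*)$. Parametrize by $U$ a ball of small uniform radius in $D\times\Sigma$ around the given point, with uniform bounds. Let $\lambda_U$ be the radial primitive of $2(\omega_D+\omega_\Sigma)$ on $U$. Then $\alpha_*=dt'+\lambda_U$, where $t'=t+v$ for a function $v$ on $U$ with $v(0)=0$. Since $A/\rho=O(L)$, all derivatives of $v$ are $O(L)$. We claim that, in the coordinates $U\times\R_{t'}$,
\begin{equation}\label{close}
\alpha_L-\alpha_*\to0,\qquad G_L-g_*\to0\qquad\text{as }L\to\infty,
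\end{equation}
uniformly and with all derivatives.

A point $z\in\C^n$ near $D$ is a smooth function of $\pi(z)$ and $e^{-it}s$, with uniform bounds near the origin. In our chart, each derivative of $e^{-it}s$ is at most a power of $L$ times $e^{-c\sqrt L}$. Hence $\lambda_0-\pi^*(\lambda_0|_D)\to0$. Also $\chi a\to0$. This proves \eqref{close} where $\chi=0$, and shows that $\alpha_0+A\,d\varphi$ is bounded in the chart.

Where $\chi\neq0$, we use \eqref{basic} and \eqref{asym} to get
$$\frac{dy}{\sqrt2\,y}=-\frac{da}{\sqrt2\,a}=-dr+o(1),$$
$$\frac{d^cy}{\sqrt2\,y}=-\frac{a(d\varphi-\alpha_0)}{\sqrt2}=-\frac{(A-T)\,d\varphi-a(\alpha_0+A\,d\varphi)}{\sqrt2}=-\rho\,d\varphi+o(1).$$
In particular, the projection of our chart to $Y$ has bounded derivatives in quasi-coordinates. Since $y\to\infty$ here, Proposition~\ref{ke}(3) gives $d^cu=\pi^*d^cu_D+o(1)$ and $g_Y=g_D+g_\Sigma+o(1)$. As $g_*$ is the product metric in this region, \eqref{close} follows.

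\medskip
{\em Step 3: the origin lies outside $\{r\leq L+5\}$.} Where $\chi=1$, formula \eqref{basic} gives
$$\alpha_L=(1+T)\,dt+\mu,\qquad\mu=\lambda_0+T\,d\arg f+\tfrac12d^c(u-2\log y),$$
and $\frac12d\mu=\omega_Y$. Take quasi-coordinates $\iota:U\to Y$ centered at the origin, of a uniform size small enough to stay in this region. Let $\lambda_U$ be the radial primitive of $2\iota^*\omega_Y$, and write $\iota^*\mu-\lambda_U=dv$ with $v(0)=0$. The map
$$(x,t')\mapsto\Big(\iota(x),\frac{t'-v(x)}{1+T}\Big)$$
pulls $(\alpha_L,g[\alpha_L,G_L])$ back to exactly the cylinder of $(\lambda_U,\iota^*g_Y)$.

We check injectivity. Suppose that $\iota(x)=\iota(x')$ with $x\neq x'$. By \eqref{quasi}, the segment from $x$ to $x'$ maps to a loop with some winding number $w\neq0$ around $D$. Apart from $T\,d\arg f$, all terms of $dv$ are uniformly bounded. So $v(x')-v(x)=2\pi wT+O(1)$. Hence the chart is an embedding on $U\times[-j,j]$ once $L$ is large.

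Let $\K$ be the $C^\infty$ closure of the set of all structures on $U$ obtained from $g_*$ in Step 2 and from $g_Y$ in Step 3, for all models and all large $L$. By Propositions~\ref{ke} and \ref{disk}, it is a negative family. Given $j$, we fix $L$ so large that, on every model, $\alpha_L$ is a contact form and $g[\alpha_L,G_L]$ is $(\K,2j)$-cylindrical.

\medskip
{\em Step 4: the isotopy class.} We join $\alpha_L$ to $\alpha_0$ through natural contact forms. First replace $\beta$ by $\theta\beta$, for $0\leq\theta\leq1$. In the region of Step 3, the resulting form equals $1+T$ on $\partial_t$, and its differential is $2((1-\theta)\omega_1+\theta\omega_Y)$. So it is a contact form. In the charts of Step 2, it is $o(1)$-close to the contact form
$$dt+\lambda_0|_D+\tfrac\theta2d^cu_D+A\,d\varphi .$$
So it is a contact form there too, if $L$ was chosen large enough.

Next, deform the positive factor $1-\chi a$ to $1$. Finally, use $\alpha_\theta=\alpha_0+\theta A\,d\varphi$. By \eqref{basic},
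$$\alpha_\theta\wedge d\alpha_\theta^n=(1+\theta A)\,\alpha_0\wedge d\alpha_0^n-\frac{n\theta}2\frac{dA}{dy}\,\alpha_0\wedge dy\wedge d^cy\wedge d\alpha_0^{n-1}.$$
Since $dA/dy<0$, this is at least $\alpha_0\wedge d\alpha_0^n$. By continuity, the same holds along $D\times\R$.

\medskip
{\em Step 5: return to $M$.} Apply Lemma~\ref{transplant} to $G_L$ and to this path of forms. With $L$ and $j$ fixed, the charts at the origin lie in a fixed compact subset of $\HH$ and have bounded derivatives. So for large $k$, the metric $g[(\alpha_L)_k,(G_L)_k]$ is $(\K,j)$-cylindrical, and $(\alpha_L)_k$ is joined to $k\alpha$ through contact forms. By Gray's stability theorem, a diffeomorphism pulls this metric back to a contact metric adapted to $\xi$.
\end{proof}

\begin{corollary}\label{almost}
If $\dim M\geq5$, then for all $K,\epsilon>0$ there is a contact metric adapted to $\xi$ with $|\tau|<\epsilon$ and $\Ric|_\xi\leq-Kg|_\xi$.
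\end{corollary}

\begin{proof}
Replacing $\alpha$ by $c\alpha$ and keeping $J$ turns the cylinder of $(\lambda,g)$ into that of $(c\lambda,cg)$. For small $c$, the rescaled cylinders of $\K$ have $\tau=0$ and $\Ric|_\xi\leq-2K$. Fix such a $c$, and take $j$ large in Theorem~\ref{cyl}.
\end{proof}

\section{Torsion and the curvature of the Reeb direction}\label{s6}

The metrics above have $\Ric(X,X)$ close to $2n$. By \eqref{reeb} and Lemma~\ref{curv}, we need to create torsion which vanishes nowhere and has comparatively small divergence. The bundle $\mathcal S$ has real rank $d=n(n+1)$, and
$$d>2n+1\qquad\text{for }n\geq2 .$$
This inequality will allow us to avoid zeros.

We begin with local building blocks. For $(\lambda,g)\in\K$, give $U\times[-1,1]$ the product metric $g+d\sigma^2$. Let $B(r)$ be the ball of radius $r$ around the origin.

\begin{lemma}\label{waves}
There is $r_0>0$, depending only on $\K$, with the following property. For every integer $p\geq1$ there is $C$ such that, for all large $\nu$ and every member of $\K$, there are sections $E_1,\dots,E_d$ of $\mathcal S$ supported in $B(2r_0)$ whose derivatives $H_i=\partial_\sigma E_i$ satisfy:

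(1) $|H_i|\leq C$ and $|\nabla H_i|\leq C\nu$;

(2) $|\dv H_i|\leq C\nu^{-p}$;

(3) $|\sum c_iH_i|\geq|c|/C$ on $B(\frac32r_0)$, for all $c\in\R^d$.

\noindent For fixed $p$ and $\nu$, the $E_i$ are bounded in $C^\infty$, uniformly over $\K$.
\end{lemma}

\begin{proof}
Choose $d/2$ complex linear forms on $T_0U$ whose squares are a basis of the complex symmetric bilinear forms. Let $\ell$ be one of them. Since $n\geq2$, there is a real linear function $x$ whose gradient at $0$ is a unit vector in $\ker\ell$. Extend $\ell$ near $0$ as a $(1,0)$-form with $\ell(\nabla x)=0$.

The map $\mathcal S\to T^*U$, $b\mapsto b(\nabla x,\cdot)$, is onto near $0$. Let $R$ be a smooth right inverse. For sections $b$ of $\mathcal S\otimes\C$,
$$\dv(e^{i\nu x}b)=e^{i\nu x}\big(i\nu\,b(\nabla x,\cdot)+\dv b\big).$$
Take a cutoff $\chi$ supported in $B(2r_0)$ and equal to $1$ on $B(\frac32r_0)$, and put
$$b_0=\chi\sigma\ell^2,\qquad b_{j+1}=iR(\dv b_j),\qquad \mathcal E=e^{i\nu x}\sum_{j=0}^p\nu^{-j}b_j .$$
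The divergence telescopes to $\dv\mathcal E=\nu^{-p}e^{i\nu x}\dv b_p$. On $B(\frac32r_0)$, we have $\partial_\sigma\mathcal E=e^{i\nu x}\ell^2+O(1/\nu)$.

Take the real and imaginary parts of the $d/2$ tensors $\mathcal E$. They satisfy (1)--(3), provided $r_0$ is so small that the squares $\ell^2$ remain a basis. All choices can be made with uniform bounds, since $\K$ is compact.
\end{proof}

\begin{theorem}\label{main}
If $\dim M\geq5$, then for every $K>0$ there is a contact metric adapted to $\xi$ with $\Ric\leq-Kg$.
\end{theorem}

\begin{proof}
Let $\K$ be given by Theorem~\ref{cyl}, and choose $\kappa>0$ such that its members have $\Ric\leq-\kappa$.

\medskip
{\em Step 1: shortening the Reeb direction.} For small $q>0$, take a $(\K,j)$-cylindrical contact metric $\alpha^2+g_\xi$ with $j\geq e^{1/q}$. Put
$$\hat g=q^2\alpha^2+g_\xi,\qquad\hat X=X/q .$$
In the cylindrical charts, use the coordinate $\sigma=qt$. Every point is then the center of a chart $U\times[-1,1]$ in which
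$$(q\alpha,\ d\alpha,\ \hat g)=(d\sigma,\ d\lambda,\ g+d\sigma^2)+o(1)$$
for some $(\lambda,g)\in\K$. Here $o(1)$ tends to zero with $q$, in every $C^r$ and uniformly over $M$.

Choose a maximal $r_0$-separated set in $(M,\hat g)$, with $r_0$ as in Lemma~\ref{waves} and small enough that balls of radius $10r_0$ lie in these charts. The balls of radius $r_0$ around these points cover $M$. We color the points with $N_0$ colors, where $N_0$ is independent of $q$, so that the balls of radius $3r_0$ of any one color are disjoint.

At each point of this set, take the sections of Lemma~\ref{waves} and project them to the bundle $\mathcal S$ of $\xi$. For fixed $p,\nu$ and small $q$, they satisfy (1)--(3) on $M$, with $\hat\nabla_{\hat X}$ in place of $\partial_\sigma$, a larger $C$, and radius $r_0$ in (3).

\medskip
{\em Step 2: avoiding zeros.} We claim that some linear combination $E$ of all these sections, with coefficients at most $1$, satisfies
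\begin{equation}\label{lower}
|H|\geq C^{-1}\nu^{-p_0}\ \text{ on }M,\qquad\text{where }H=\hat\nabla_{\hat X}E .
\end{equation}
Here $p_0$ depends only on $n$ and $N_0$. The constants $C$ may depend on $p$, but not on $\nu$ or $q$. We proceed one color at a time, as in Donaldson's globalization argument \cite{don}.

Start with $E=0$ and $\delta=1$. Suppose that $|H|\geq\delta$ on the $r_0$-balls of the colors already treated. We always have $|H|\leq C$ and $|\hat\nabla H|\leq C\nu$. On an $r_0$-ball of the next color, write $H=\sum h_iH_i$. By (1) and (3), the map $h$ to $\R^d$ is $C\nu$-Lipschitz. So for $\delta'\leq1$, the $\delta'$-neighborhood of its image has volume at most
$$C(\nu/\delta')^{2n+1}\delta'^d\leq C\nu^{2n+1}\delta' .$$

Choose $C_1\geq1$ so that $|c|\leq\delta/C_1$ implies $|\sum c_iH_i|\leq\delta/2$. For $\delta'=\delta^d\nu^{-2n-1}/C_2$ with $C_2$ large, the neighborhood above cannot contain the ball of radius $\delta/C_1$. Hence there is $c$ in that ball with $|h+c|\geq\delta'$ everywhere.

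Add $\sum c_iE_i$ to $E$, and do the same on all balls of this color. The supports are disjoint. So the earlier lower bound is at worst halved, and $|H|\geq\delta'/C$ on the new balls. After $N_0$ steps, we obtain \eqref{lower}.

Now take $p=p_0+1$. By (2), we have $|\dv H|\leq C\nu^{-p_0-1}$. We fix $\nu$ so large that
\begin{equation}\label{div}
|\dv H|\leq\tfrac12\sqrt\kappa\,|H|\qquad\text{on }M .
\end{equation}
From now on, $E$ is bounded in $C^\infty$ and $|H|$ is bounded below, independently of $q$.

\medskip
{\em Step 3: the deformation.} Put $\hat g_\epsilon=q^2\alpha^2+g_\xi(e^{2\epsilon E}\cdot,\cdot)$. In each chart, this is $o(1)$-close to a metric as in Lemma~\ref{curv}, with $Z=[-1,1]$. So for a $\hat g$-unit vector $V=x\hat X+Y$ with $Y\in\xi$,
$$\Ric(V,V)\leq-\epsilon^2x^2|H|^2+2\epsilon|x||Y||\dv H|-\kappa|Y|^2+C\epsilon(\epsilon^2x^2+|Y|^2)+o(1).$$
By \eqref{div}, the first three terms add up to at most $-\frac12(\epsilon^2x^2|H|^2+\kappa|Y|^2)$. Fix $\epsilon$ small. Then there is $c>0$ such that $\Ric(\hat g_\epsilon)\leq-c\,\hat g_\epsilon$ for all small $q$.

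Finally, $q^2\hat g_\epsilon=(q^2\alpha)^2+q^2g_\xi(e^{2\epsilon E}\cdot,\cdot)$ is a contact metric for the form $q^2\alpha$. Its Ricci curvature is at most $-c/q^2$, which is below $-K$ for small $q$.
\end{proof}

\section{Curvature of contact metrics in dimension 3}\label{s7}

We now let $n=1$. On $\xi$, we have $\nabla X=J+S$, where $S$ is symmetric and trace free. If its eigenvalues are $\pm\mu$, with $\mu\geq0$, then \eqref{reeb} reads $\Ric(X,X)=2-2\mu^2$. Where $\mu>0$, there is a unit vector $e_1\in\xi$, unique up to sign, such that
$$\nabla_{e_1}X=(\mu+1)e_2,\qquad\nabla_{e_2}X=(\mu-1)e_1,\qquad\text{where }e_2=Je_1 .$$
Up to sign conventions, this is the usual torsion eigenframe, used for instance in \cite[Section 2]{hoz}.

\begin{theorem}\label{three}
If a contact metric on a closed 3-manifold has nowhere vanishing torsion, then
$$\int_M\frac{(\mu+1)\Ric(e_1,e_1)+(\mu-1)\Ric(e_2,e_2)}{\mu}\,dVol=0 .$$
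In particular, no contact metric on a closed 3-manifold has negative Ricci curvature.
\end{theorem}

\begin{proof}
For a unit vector field $e$ in dimension 3, Bochner's formula gives
$$\dv\big(\nabla_ee-(\dv e)e\big)=\Ric(e,e)+\tr\big((\nabla e)^2\big)-(\tr\nabla e)^2=\Ric(e,e)-2\det(\nabla e|_{e^\perp}).$$
The vectors $\nabla_{e_i}e_i$ lie in $\xi$, and $\nabla_XX=0$. So for both $e=e_1$ and $e=e_2$, the field on the left equals
$$W=\nabla_{e_1}e_1+\nabla_{e_2}e_2,$$
which is globally defined. Write $\nabla_Xe_1=be_2$, so that $\nabla_Xe_2=-be_1$. Since $g(\nabla_{e_2}e_1,X)=1-\mu$ and $g(\nabla_{e_1}e_2,X)=-1-\mu$, we obtain
$$\dv W=\Ric(e_1,e_1)-2b(\mu-1)=\Ric(e_2,e_2)+2b(\mu+1).$$
Eliminating $b$ gives
$$2\mu\dv W=(\mu+1)\Ric(e_1,e_1)+(\mu-1)\Ric(e_2,e_2),$$
and the integral formula follows. If $\Ric<0$, then $\mu>1$ everywhere. The integrand would then be negative, which is a contradiction.
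\end{proof}

The flat contact metric on $T^3$ shows that $\Ric\leq0$ is possible. Theorems~\ref{main} and \ref{three} together prove Theorem~\ref{intro}.

\end{document}
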